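\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{Theorem}{Theorem}
\newtheorem*{prop}{Proposition}
\newtheorem*{lem}{Lemma}
\newtheorem*{cor}{Corollary}
\numberwithin{equation}{section}

\newcommand{\lie}[1]{\mathfrak{#1}}
\newcommand{\bc}{\mathbf C}
\newcommand{\bz}{\mathbf Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\cD}{\mathcal D}
\newcommand{\cI}{\mathcal I}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\het}{ht}
\DeclareMathOperator{\Op}{Op}

\begin{document}

\title[The strong Macdonald conjecture for all weights]{Weyl modules for the current superalgebra and the strong Macdonald conjecture for all weights}
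\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\lie g$ be a simple Lie algebra and $\xi$ an odd variable. The Macdonald polynomials are the characters of the derived local Weyl modules of $\lie g\otimes\bc[x,\xi]$. We compute the self--extensions of these objects. For every dominant weight $\lambda$ they form the algebra of differential forms on the affine space of classical $\lambda$--opers for the Langlands dual of $\lie g$. The Euler characteristic of this statement is Macdonald's norm formula. Its part of degree zero in $\xi$ is the computation of extensions which comes from BGG reciprocity for current algebras. The case $\lambda=0$ is the strong Macdonald conjecture, of which we obtain an algebraic proof. We also prove the nonsymmetric version of the theorem.
\end{abstract}

\maketitle

\section*{Introduction}

Bennett, Chari and Manning \cite{BCM} proposed that the graded representations of a current algebra $\lie g[x]$ satisfy a form of BGG reciprocity, with the global and local Weyl modules sharing the role of the Verma modules. They proved this for $\lie{sl}_2$. Type $A$ was settled in \cite{BBCKL} and the general case in \cite{CI}. Reciprocity shows that the category is glued from strata indexed by the dominant weights, the stratum of $\lambda$ being governed by a ring $\mathbb A_\lambda$ of symmetric polynomials. In homological terms, $\Ext^*(V(\mu),W_{\rm loc}(\lambda)^\vee)$ vanishes unless $\mu\ge\lambda$, and for $\mu=\lambda$ it is the exterior algebra Koszul dual to $\mathbb A_\lambda$. On characters, these two facts are the orthogonality and the norm formula for the Macdonald polynomials $P_\lambda(q,t)$ at $t=0$.

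The second parameter appears on passing to the Lie superalgebra $\lie g[x,\xi]$, whose Euler form is the full Macdonald scalar product. Khoroshkin \cite{Kh} showed that the local Weyl modules must then be replaced by complexes, with characters $P_\lambda(q,t)$. Feigin, Kato, Khoroshkin and Makedonskyi \cite{FKKM} studied these complexes by means of a categorical action of the double affine Hecke algebra, and treated $\lie{sl}_2$ in detail. What remains is to find the algebras which govern the strata, that is, the self--extensions of these complexes.

Already for $\lambda=0$ this is a deep question. The algebra is then $H^*(\lie g[x,\xi],\lie g)$, and its description is Feigin's form of Hanlon's strong Macdonald conjecture \cite{Ha}. It was proved by Fishel, Grojnowski and Teleman \cite{FGT} using a Laplacian, and extended to parahoric subalgebras by Slofstra \cite{Sl}. For general $\lambda$, to our knowledge, what was known is the Euler characteristic, by Cherednik's proof of the norm formula \cite{Ch1}, and the two degenerations: $t=0$ as above, and $q=0$, which belongs to the theory of equivariant coherent sheaves on $\lie g$ (see \cite{Be}).

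Our main result, Theorem \ref{main}, gives the answer for all $\lie g$ and $\lambda$. The algebra is free supercommutative, and restriction to the Cartan subalgebra identifies it with the differential forms on an explicit affine space $\Op^\lambda$. This space is the classical limit of the space of $\lambda$--opers which occurs in the theory of affine algebras at the critical level \cite{FG,FT}. Theorem \ref{iwahori} is the corresponding result for the Iwahori subalgebra. The proofs use neither \cite{FGT} nor the norm formula.

The method is as follows. We invert the morphisms whose cones have weights in an open ball with $0$ on its boundary, and let the ball grow from the empty set to a half space. The endomorphisms of the trivial module change only when a multiple of a root enters the ball. We bound the change by moving the Iwahori subalgebra through its apartment, and show that it is one affine blow--up. This procedure lifts Cherednik's recursion by intertwining operators \cite{Ch2}. The functors which move the Iwahori subalgebra are Atiyah flops. They are a form of the Demazure--Lusztig functors of \cite{BR,FKKM}, and we construct them from tilting bundles as in \cite{VdB}. Their use to prove orthogonality follows the idea of eigenobjects in \cite{FKKM}, and the use of convex sets of weights is familiar from the theory of windows \cite{HLS}.

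Section \ref{prelim} fixes notation and Section \ref{mainresult} states the theorems. Section \ref{characters} computes Hilbert series and gives the combinatorial consequences. Section \ref{flops} constructs the functors. Section \ref{red} reduces the theorems to one proposition, which is proved in Section \ref{last}. We remark that we compute cohomology algebras only. We do not prove that the underlying dg algebras are formal, and we do not determine the cohomology modules of the Weyl complexes.

\section{Preliminaries}\label{prelim}

\subsection{} All vector spaces are over $\bc$ and all duals are graded duals. Our complexes have a cohomological degree, a $q$--degree and a $t$--degree. We record these in a monomial $y^iq^jt^k$, and write $\HH(V)$ for the Hilbert series in $y,q,t$. Inequalities between series are coefficientwise. For a monomial $\theta$, let $\theta V$ be the shift of $V$ with Hilbert series $\theta\,\HH(V)$.

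Let $\lie g$ be a simple Lie algebra of rank $r$, with simply connected group $G$, Cartan subalgebra $\lie h$, roots $R$, Weyl group $W$ and weight lattice $P$. We identify $\lie h$ and $\lie h^*$ by an invariant form and put $S=\bc[\lie h]$, with generators of degree $t$. Given a positive system $R^+$ with half sum $\rho$, we set $\het\alpha=\la\rho,\alpha^\vee\ra$, the height of the \emph{coroot}. For $\lambda\in P^+$, let $V(\lambda)$ be the simple $\lie g$--module of highest weight $\lambda$.

\subsection{}\label{cochains} Let $\cI$ be the category of finite--dimensional modules for $\lie g[x,\xi]=\lie g\otimes\bc[x,\xi]$ which are graded compatibly with the degrees in $x$ and $\xi$. Its simple objects are the shifts of the $V(\lambda)$. Let $C_{\lie g}$ be the Chevalley--Eilenberg algebra of $x\lie g[x]\oplus\xi\lie g[x]$. It is freely generated by the components of an odd series $\psi=\sum_{k\ge1}\psi_kx^k$ and an even series $\varphi=\sum_{k\ge0}\varphi_kx^k$ with values in $\lie g$, and
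$$\delta\psi=-\tfrac12[\psi,\psi],\qquad \delta\varphi=-[\psi,\varphi],\qquad \deg\psi_k=yq^k,\qquad\deg\varphi_k=tq^k.$$
Let $\cD_{\lie g}$ be the derived category of graded $G$--equivariant dg $C_{\lie g}$--modules, and put $\cV(\lambda)=C_{\lie g}\otimes V(\lambda)$. In such a category, $\Hom$ will denote the derived complex of morphisms, summed over all shifts in $q$ and $t$, and $\Ext$ its cohomology. Thus $\Hom(\cV(\mu),\cV(\lambda))$ is the relative cochain complex
$$C^*\bigl(\lie g[x,\xi],\lie g;V(\mu)^*\otimes V(\lambda)\bigr).$$
It computes extensions in $\cI$, a class of degree $y^iq^jt^k$ being an extension of length $i+k$.

Restricting $\varphi$ and $\psi$ to $\lie h$ gives a quotient $\Omega_\infty$ of $C_{\lie g}$ with zero differential. In it we write $h(x)$ for $\varphi$. It has two odd derivations which kill $\psi$, namely
$$Dh(x)=\psi'(x),\qquad dh(x)=x\psi'(x),$$
of degrees $yq/t$ and $y/t$. The first makes $\Omega_\infty$ the algebra of differential forms on $\lie h[[x]]$. The second makes it the algebra of relative forms for the map $\lie h[[x]]\to\lie h$, $h(x)\mapsto h(0)$.

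\subsection{}\label{quotients} We recall some facts on quotients from \cite{Dr,Ke,Ne}. Let $\cD$ be the derived category of a small dg category, and $\Sigma$ a set of objects of the dg category. We write $\Hom_\Sigma$, $\End_\Sigma$ and $\Ext_\Sigma$ for morphisms in the Verdier quotient of $\cD$ by the localizing subcategory generated by the shifts of $\Sigma$.

Between objects of the dg category, $\Hom_\Sigma$ is computed by \emph{Drinfeld's model}: for each $Y\in\Sigma$ one freely adjoins an endomorphism $\varepsilon_Y$ of degree $y^{-1}$ with $\delta\varepsilon_Y=\mathrm{id}_Y$. If the dg category is $S$--linear and its morphism complexes are sums of bounded complexes of free $S$--modules, the $\varepsilon_Y$ may be adjoined $S$--linearly, and we shall do so. For compact objects $F$ and $Y$ there is an exact triangle
\begin{equation}\label{cone}
\Hom_\Sigma(Y,X)\otimes^L_{\End_\Sigma(Y)}\Hom_\Sigma(F,Y)\to\Hom_\Sigma(F,X)\to\Hom_{\Sigma\cup\{Y\}}(F,X).
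\end{equation}
The first term is computed by the K\"unneth spectral sequence, which starts from $\Tor$ over $\Ext_\Sigma(Y,Y)$.

\subsection{}\label{alcoves} Let $A$ be an alcove for the hyperplanes $\alpha\in\bz$ in the real form of $\lie h$, and let $p\in A$. Put $k_\alpha(A)=\lceil-\alpha(p)\rceil$, so that $k_\alpha(A)+k_{-\alpha}(A)=1$, and set
$$\lie i_A^+=x\lie h[x]\oplus\bigoplus_{\alpha\in R}x^{k_\alpha(A)}\lie g_\alpha[x],\qquad \lie i_A=\lie h\oplus\lie i_A^+.$$
We call $A$ \emph{standard} if $\lie i_A=\lie b+x\lie g[x]$ for a Borel subalgebra $\lie b\supset\lie h$.

Let $C_A$ be the Chevalley--Eilenberg algebra of $\lie i_A^+\oplus\xi\lie i_A$, graded as in Section \ref{cochains} and also by $P$. It contains $S$, and the elements of $S$ are cocycles. Let $\cD_A$ be the derived category of dg $C_A$--modules with these gradings, and $\cO(\mu)$ the free module on a generator of weight $\mu$. Morphisms preserve weights. We regard a subset $\Sigma$ of $P$ as the set of objects $\cO(\mu)$, $\mu\in\Sigma$. For a root $\alpha$ and an object $M$, let $M/\alpha$ be the cone of $\alpha:tM\to M$.

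If $\lambda\notin\Sigma$, then restricting to $\lie h$ and taking the part of weight $\lambda$ kills $\Sigma$. This gives a homomorphism of $S$--algebras
$$\res:\Ext_\Sigma(\cO(\lambda),\cO(\lambda))\to\Omega_\infty.$$
For a coweight $\nu$, let $A^\nu$ be the alcove with $k_\alpha(A^\nu)=k_\alpha(A)+\la\alpha,\nu\ra$.

\begin{lem} The complex $\Hom_\Sigma(\cO(\lambda),\cO(\mu))$ is bounded below in $q$--degree, and replacing $A$ by $A^\nu$ shifts it by $q^{\la\mu-\lambda,\nu\ra}$. If $\lambda=\mu\notin\Sigma$, it lies in nonnegative $q$--degrees and its part of $q$--degree zero is $S$.
\end{lem}

\begin{proof} Give the generators dual to $x^k\lie g_\alpha$ the auxiliary degree $k+\alpha(p)$, and those dual to $x^k\lie h$ the auxiliary degree $k$. This is positive except on $S$, and in a fixed weight it differs from the $q$--degree by a constant. The statements on degrees now follow from Drinfeld's model. The statement on $A^\nu$ follows by conjugating with $x^\nu$.
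\end{proof}

\section{The Main Result}\label{mainresult}

\subsection{}\label{opers} Let $\check{\lie g}$ be the Langlands dual of $\lie g$. We identify its Cartan subalgebra with $\lie h$, and let $e_\alpha\in\check{\lie g}$ be a root vector for $\alpha^\vee$. Fix a positive system $R^+$ and let $p_-$ be the sum of the $e_{-\alpha}$ over the simple roots. Call $\mathbf m=(m_\alpha)\in\bz_{\ge0}^{R^+}$ \emph{admissible} if $m_\alpha\le m_\gamma\le m_\alpha+m_\beta$ whenever $\gamma^\vee=\alpha^\vee+\beta^\vee$. In this case $\lie n_{\mathbf m}=\bigoplus_{\alpha\in R^+}x^{m_\alpha}\bc[[x]]e_\alpha$ is a Lie algebra, and we can form the quotient by the adjoint action
$$Z(\mathbf m)=\bigl(p_-+\lie h[[x]]+\lie n_{\mathbf m}\bigr)/\exp\lie n_{\mathbf m}.$$
A coordinate dual to $x^ke_\alpha$ has degree $q^kt^{\het\alpha+1}$. The \emph{Miura map} $\lie h[[x]]\to Z(\mathbf m)$ sends $h(x)$ to the class of $p_-+h(x)$.

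\begin{lem}
{\rm(i)} $\bc[Z(\mathbf m)]$ is a polynomial ring. The degrees of its generators are counted by
\begin{equation}\label{gens}
\frac1{1-q}\Bigl(rt+(t-1)\sum_{\alpha\in R^+}q^{m_\alpha}t^{\het\alpha}\Bigr).
\end{equation}

{\rm(ii)} The Miura map embeds the differential forms on $Z(\mathbf m)$ in $(\Omega_\infty,D)$. If all $m_\alpha\ge1$, then $h(0)$ is part of a system of coordinates on $Z(\mathbf m)$, and the relative forms over $\lie h$ embed in $(\Omega_\infty,d)$.

{\rm(iii)} Let $P_1,\dots,P_r$ be basic invariants of $W$. If all $m_\alpha=1$, then $\bc[Z(\mathbf m)]$ is freely generated over $S$ by the coefficients of the positive powers of $x$ in the $P_i(h(x))$.
\end{lem}

\begin{proof} The argument is Kostant's \cite{Ko}. The map $\operatorname{ad}p_-$ is injective on $\lie n_{\mathbf m}$. Let $\lie s$ be a bigraded complement to its image in $\lie h[[x]]+\lie n_{\mathbf m}$. By induction on height, the action map
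$$\exp\lie n_{\mathbf m}\times(p_-+\lie s)\to p_-+\lie h[[x]]+\lie n_{\mathbf m}$$
is an isomorphism, also modulo any power of $x$. This gives (i).

If $h(0)$ is regular, then $[\lie n_{\mathbf m},p_-+h(x)]$ is a complement to $\lie h[[x]]$. So the truncated Miura maps are generically \'etale, which gives (ii). The elements in (iii) are functions on $Z(\mathbf m)$ and are algebraically independent over $S$. They have the degrees required by \eqref{gens}, because $\sum_it^{\deg P_i}=rt+(t-1)\sum_{\alpha\in R^+}t^{\het\alpha}$.
\end{proof}

The Chevalley involution shows that these subalgebras of $\Omega_\infty$ do not change when $R^+$ is replaced by $-R^+$.

\subsection{} For $\lambda\in P^+$, let $\Op^\lambda$ be $Z(\mathbf m)$ with $m_\alpha=\la\lambda,\alpha^\vee\ra$, and let $\Omega(\Op^\lambda)\subset(\Omega_\infty,D)$ be its algebra of differential forms.

We write $\Ext_{<\lambda}$ for $\Ext_\Sigma$ in $\cD_{\lie g}$, where $\Sigma=\{\cV(\nu):\nu<\lambda\}$. Equivalently, these are morphisms in the quotient of $D^b(\cI)$ by the simple modules of smaller highest weight. Let $\nabla(\lambda)$ be the projection of $\cV(\lambda)$ to the right orthogonal of $\Sigma$. This is the derived form of the dual local Weyl module, and
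$$\Ext_{<\lambda}(\cV(\mu),\cV(\lambda))=\Ext(\cV(\mu),\nabla(\lambda)).$$
For $\mu=\lambda$ this is the algebra of self--extensions of $\nabla(\lambda)$, and we denote it by $\mathbb E_\lambda$. Restricting to $\lie h$ and taking weight $\lambda$ gives a homomorphism $\res:\mathbb E_\lambda\to\Omega_\infty$.

\begin{Theorem}\label{main} Let $\lie g$ be a simple Lie algebra and $\lambda,\mu\in P^+$.

{\rm(i)} $\Ext(\cV(\mu),\nabla(\lambda))=0$ unless $\mu\ge\lambda$.

{\rm(ii)} The map $\res$ is an isomorphism of graded algebras $\mathbb E_\lambda\cong\Omega(\Op^\lambda)$.
\end{Theorem}

\subsection{}\label{generic} We now state the nonsymmetric theorem. For $c\in P\otimes\mathbf R$ put
$$\Sigma(c)=\{\mu\in P:|\mu-c|<|c|\},\qquad E(c)=\End_{\Sigma(c)}(\cO(0)).$$
The sets $\Sigma(sc)$ increase with $s>0$. A weight $\mu\neq0$ enters when the ray crosses the hyperplane $2(\mu,\cdot)=(\mu,\mu)$. Call $c$ \emph{generic} if it is orthogonal to no nonzero weight and its ray crosses these hyperplanes one at a time. This excludes countably many linear hyperplanes.

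A generic $c$ determines the positive system $R^+(c)=\{\alpha:(c,\alpha)>0\}$ and the admissible family $m_\alpha=\lceil\la c,\alpha^\vee\ra\rceil$. Let $Z(c)$ be the corresponding space and $\Omega(c)\subset(\Omega_\infty,d)$ its algebra of relative forms.

\begin{Theorem}\label{iwahori} If $A$ is standard and $c$ is generic, then $\res$ is an isomorphism $H^*E(c)\cong\Omega(c)$.
\end{Theorem}

If the weights are ordered by their distance from a point $c_0$, the stratum of $\lambda$ is governed by $E(c_0-\lambda)$. For small $c_0$ in the appropriate chamber, this order refines the one which defines the nonsymmetric Macdonald polynomials.

\section{Characters}\label{characters}

\subsection{}\label{blowup} We first compare the spaces $Z(\mathbf m)$ for neighbouring $\mathbf m$. Let $\mathbf m$ and $\mathbf m^+$ be admissible with positive entries, and suppose that $\mathbf m^+$ is obtained by increasing the entry $m=m_\alpha$ by one. Let $Z,Z^+$ be the two spaces and $\Omega,\Omega^+$ their algebras of relative forms. Put $\zeta=q^mt^{\het\alpha}$.

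\begin{lem} There is a system of free generators of $\bc[Z]$ over $S$ which contains an element $f$ of degree $t\zeta$ such that $\bc[Z^+]=\bc[Z][f/\alpha]$. Hence $\Omega^+=\Omega[f/\alpha,df/\alpha]$, and with $\overline\Omega=\Omega/(\alpha,df)$ we have
\begin{equation}\label{jump}
\HH(\Omega^+)-\HH(\Omega)=\frac{\zeta+y\zeta/t}{1-\zeta}\,\HH(\overline\Omega).
\end{equation}
\end{lem}

\begin{proof} Write $\lie n$ and $\lie n^+$ for $\lie n_{\mathbf m}$ and $\lie n_{\mathbf m^+}$. Let $\ell$ be the coefficient of $x^me_\alpha$, viewed as a function on $p_-+\lie h[[x]]+\lie n$. Since $\mathbf m^+$ is admissible, $\ell$ vanishes on $[\lie n,\lie n]$ and on $[p_-,\lie n]$. So $\lie n^+$ is an ideal of $\lie n$ and $\ell$ is invariant under $\exp\lie n^+$. We may also choose $\lie s$ to contain $x^me_\alpha$, and then the restriction $f$ of $\ell$ to $p_-+\lie s\cong Z$ is a coordinate.

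The quotient of $p_-+\lie h[[x]]+\lie n$ by $\exp\lie n^+$ is $Z\times\bc$, where the coordinate $u$ on $\bc$ comes from $\exp(\bc x^me_\alpha)$. After rescaling $u$ we have $\ell=f-\alpha u$, and $Z^+$ is the locus $\ell=0$. Finally,
$$\HH(\Omega^+)=\HH(\Omega)\frac{(1-t\zeta)(1+y\zeta/t)}{(1-\zeta)(1+y\zeta)},\qquad \HH(\overline\Omega)=\HH(\Omega)\frac{1-t}{1+y\zeta},$$
and \eqref{jump} follows.
\end{proof}

\subsection{} Write $(a)_\infty=\prod_{k\ge0}(1-aq^k)$, and for $\lambda\in P^+$ put $\zeta_\alpha=q^{\la\lambda,\alpha^\vee\ra}t^{\het\alpha}$. By \eqref{gens},
\begin{equation}\label{poincare}
\HH(\Omega(\Op^\lambda))=\left(\frac{(-yq)_\infty}{(t)_\infty}\right)^{r}\prod_{\alpha\in R^+}\frac{(\zeta_\alpha)_\infty\,(-yq\zeta_\alpha)_\infty}{(t\zeta_\alpha)_\infty\,(-yq\zeta_\alpha/t)_\infty}.
\end{equation}
By Theorem \ref{main}, this gives the dimension of every graded piece of $\mathbb E_\lambda$.

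Now set $y=-1$. By Weyl's integration formula, the Euler characteristic of $\Hom(\cV(\mu),\cV(\lambda))$ is $((q)_\infty/(t)_\infty)^r\la\chi_\mu,\chi_\lambda\ra$. Here $\chi_\lambda$ is the character of $V(\lambda)$, and $\la g_1,g_2\ra$ is the constant term of $|W|^{-1}\overline{g_1}g_2\prod_{\alpha\in R}(e^\alpha)_\infty/(te^\alpha)_\infty$. On Euler characteristics, \eqref{cone} is one step of the Gram--Schmidt process. Hence passing to $\Ext_{<\lambda}$ replaces $\chi_\lambda$ by $P_\lambda(q,t)$. Part (i) of the theorem becomes the orthogonality of the $P_\lambda$, and part (ii) becomes the norm formula \cite{Ch1,Ma},
$$\la P_\lambda,P_\lambda\ra=\prod_{\alpha\in R^+}\frac{(\zeta_\alpha)_\infty\,(q\zeta_\alpha)_\infty}{(t\zeta_\alpha)_\infty\,(q\zeta_\alpha/t)_\infty}.$$

\subsection{} We note some special cases. The part of $\mathbb E_\lambda$ of $t$--degree zero is the corresponding algebra for $\lie g[x]$. It is an exterior algebra with a generator of degree $yq^k$ for each simple root $\alpha$ and each $1\le k\le\la\lambda,\alpha^\vee\ra$. This is the Koszul dual of the ring $\mathbb A_\lambda$ of \cite{BCM}.

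If $\lambda$ is zero or minuscule, no quotient is involved, and
$$H^*\bigl(\lie g[x,\xi],\lie g;V(\lambda)^*\otimes V(\lambda)\bigr)\cong\Omega(\Op^\lambda).$$
Since $\Op^0$ is the space of arcs in $\lie h/W$, the case $\lambda=0$ is the theorem of \cite{FGT} on $\lie g[x,\xi]$.

For $\lie{sl}_2$ and $\lambda=n\omega$, write $h(x)=\sum h_kx^k$ and $h(x)^2=\sum p_kx^k$. Then $\mathbb E_\lambda$ is freely generated by $h_0,\dots,h_{n-1},p_n,p_{n+1},\dots$ and their images under $D$.

\section{Moving the Iwahori subalgebra}\label{flops}

\subsection{}\label{springer} Let $\lie p=\lie l\oplus\lie p^+$ be a parahoric subalgebra containing $\lie i_A$, with Levi factor $\lie l\supset\lie h$, and let $\lie b=\lie l\cap\lie i_A$. Let $L\supset B$ be the corresponding groups, enlarged by the torus which defines the $q$-- and $t$--gradings. Let $C_{\lie p}$ be the Chevalley--Eilenberg algebra of $\lie p^+\oplus\xi\lie p$, and $\cD_{\lie p}$ its derived category of $L$--equivariant dg modules. As a module over $\bc[\lie l]$, $C_{\lie p}$ is a sum of bounded complexes of free modules.

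The algebra $C_A$ is the cochain complex of the nilradical of $\lie b$ with coefficients in $C_{\lie p}\otimes_{\bc[\lie l]}\bc[\lie b]$, and the cohomology of a unipotent group is that of its Lie algebra. Comparing compact generators, we see that $\cD_A$ is the derived category of $B$--equivariant dg modules over $C_{\lie p}\otimes_{\bc[\lie l]}\bc[\lie b]$. In other words, it consists of the $L$--equivariant $C_{\lie p}$--modules on the Grothendieck--Springer variety $\widetilde{\lie l}=L\times^B\lie b$.

The map $\widetilde{\lie l}\to\lie l$ gives a functor $\pi^*:\cD_{\lie p}\to\cD_A$ with a right adjoint $\pi_*$. Both commute with direct sums, and
$$\pi_*\cO(\mu)=C_{\lie p}\otimes_{\bc[\lie l]}R\Gamma(\widetilde{\lie l},\cO(\mu)).$$
For an $L$--module $V$, the object $\pi^*(C_{\lie p}\otimes V)$ is the cochain complex of $\lie i_A^+\oplus\xi\lie i_A$ with coefficients in $V$. It is filtered by shifts of the $\cO(\mu)$, where $\mu$ runs over the weights of $V$.

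\subsection{}\label{flop} Let $A$ and $A'$ be adjacent alcoves. There is a unique root $\alpha$ with $k_\alpha(A')=k_\alpha(A)+1$, and we call it the root of the crossing $A\to A'$. Put $k=k_\alpha(A)$ and $\lie p=\lie i_A+\lie i_{A'}$.

\begin{prop} For $n\in\bz$ there is an $S$--linear equivalence $\Phi_n:\cD_A\to\cD_{A'}$, commuting with shifts, with the following property. Let $j=\la\mu,\alpha^\vee\ra-n$. Then $\Phi_n\cO(\mu)$ has a filtration whose successive quotients, starting with the subobject, are
\begin{align*}
&yq^{ik}\,\cO(\mu-i\alpha)/\alpha\quad(i=j-1,\dots,1),\qquad t\,\cO(\mu), &&\text{if }j\ge1,\\
&\cO(\mu),\qquad q^{-ik}\,\cO(\mu+i\alpha)/\alpha\quad(i=1,\dots,-j), &&\text{if }j\le0.
\end{align*}
Up to a shift, $\Phi_0$ and $\Phi_{-1}$ commute with pull--back from $\cD_{\lie p}$.
\end{prop}

\begin{proof} Choose $\omega\in P$ with $\la\omega,\alpha^\vee\ra=1$. We construct $\Phi_0$, and obtain $\Phi_n$ by conjugating it with the shift of weights by $n\omega$.

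The two alcoves give opposite Borel subalgebras $\lie b,\lie b'$ of $\lie l$. The corresponding varieties $\widetilde{\lie l},\widetilde{\lie l}'$ are the two small resolutions of $\lie l\times_{\lie h/s_\alpha}\lie h$. Each is the product of the centre of $\lie l$ with the total space of $\cO_{\mathbf P^1}(-1)^{\oplus2}$, so $\cO\oplus\cO(\omega)$ is a tilting generator on each. They agree over the regular elements of $\lie l$, and the complement of this open set has codimension two.

Let $V$ be the $L$--module with basis $v_+,v_-$ of weights $\omega,\omega-\alpha$ and degrees $1,q^k$. On $\widetilde{\lie l}$ the bundle $\cO(\omega)$ is the subbundle of $V$ spanned by $v_+$. On $\widetilde{\lie l}'$ it is the quotient of $V$ by $v_-$. At a point $(\varphi,h)$ with $\varphi$ regular, the operator $\varphi-(\omega-\alpha)(h)$ maps this quotient isomorphically onto this subbundle. Hence $\cO\oplus\cO(\omega)$ on $\widetilde{\lie l}$ and $\cO\oplus t\cO(\omega)$ on $\widetilde{\lie l}'$ have the same endomorphism algebra $\Lambda$, equivariantly and over $\bc[\lie l]\otimes S$. The inclusion $\iota:\cO(\omega)\to V$ corresponds to
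$$\iota':t\cO(\omega)\to V,\qquad 1\mapsto\alpha v_++\varphi_-v_-,$$
where $\varphi_-$ is the nilpotent coordinate on $\lie b'$.

Tensoring with $C_{\lie p}$, we identify both $\cD_A$ and $\cD_{A'}$ with the derived category of equivariant dg modules over $C_{\lie p}\otimes_{\bc[\lie l]}\Lambda$. Let $\Phi_0$ be the resulting equivalence. It sends $\pi^*F$ to $\pi^*F$ and $\pi^*F\otimes\cO(\omega)$ to $t\,\pi^*F\otimes\cO(\omega)$. This proves the last assertion.

Up to twists by characters of $L$, we have exact sequences on $\widetilde{\lie l}$,
\begin{align*}
&0\to\cO(\mu)\to\Sym^{j-1}V\otimes\cO(\omega)\to\Sym^{j-2}V\to0 &&(j\ge1),\\
&0\to\Sym^{-j-1}V\otimes\cO(\omega)\to\Sym^{-j}V\to\cO(\mu)\to0 &&(j\le0).
\end{align*}
The maps between the symmetric powers are contraction with $\iota$ and multiplication by $\iota$. So $\Phi_0\cO(\mu)$ is the two--term complex obtained on replacing $\iota$ by $\iota'$. Filter it by weights, the lowest first. On the associated graded, the differential is a nonzero multiple of $\alpha$ in each weight which occurs in both terms, and $\mu$ is the only other weight. This gives the stated quotients.
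\end{proof}

\subsection{}\label{orth} Call $c\in P\otimes\mathbf R$ \emph{regular} if no $\la c,\alpha^\vee\ra$ is an integer. A \emph{predecessor} of $\mu\in P$ is a weight $\mu+i\alpha$, with $i\in\bz$ and $\alpha\in R$, which is strictly closer to $c$ than $\mu$ is. A finite set $\Sigma\subset P$ is \emph{saturated} for $c$ if it contains the predecessors of its elements. A \emph{boundary point} of $\Sigma$ is a weight outside $\Sigma$ whose predecessors lie in $\Sigma$.

For a crossing with root $\alpha$, the functor \emph{adapted to $c$} is $\Phi_n$ with $n=\lceil\la c,\alpha^\vee\ra\rceil-1$. If $\la c,\alpha^\vee\ra\notin\bz$, then all the weights other than $\mu$ in Proposition \ref{flop} are predecessors of $\mu$. By induction on the distance from $c$, the adapted functor identifies the localizing subcategories generated by a saturated set $\Sigma$. It therefore induces an equivalence of the quotients, which for a boundary point $\mu$ gives
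\begin{equation}\label{eigen}
\cO(\mu)\mapsto\begin{cases}t\,\cO(\mu),&\la\mu-c,\alpha^\vee\ra>0,\\ \cO(\mu),&\la\mu-c,\alpha^\vee\ra<0.\end{cases}
\end{equation}

\begin{lem} Let $c$ be regular.

{\rm(i)} If $\lambda\ne\mu$ are boundary points of a saturated set $\Sigma$, then $\Ext_\Sigma(\cO(\mu),\cO(\lambda))=0$.

{\rm(ii)} For compact $F$, the space $\Ext_\Sigma(F,\cO(\lambda))$ is the same for all saturated sets $\Sigma$ of which $\lambda$ is a boundary point.
\end{lem}

\begin{proof} Choose a coweight $\nu$ with $\la\lambda-\mu,\nu\ra\neq0$, and apply adapted functors along a gallery from $A$ to $A^\nu$. By \eqref{eigen} and Lemma \ref{alcoves}, the space in (i) is isomorphic to a shift of itself of nonzero $q$--degree. Since it is bounded below, it is zero.

For (ii) we may assume, by taking the union, that one set contains the other. Add the missing weights in order of increasing distance from $c$, and use (i) and \eqref{cone}.
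\end{proof}

\subsection{}\label{steps} By Lemma \ref{orth}, the algebra $H^*E(c)$ can change along a generic ray only where $c$ fails to be regular. A \emph{step} is a pair $(c,\alpha)$ such that $c$ is generic and $m=\la c,\alpha^\vee\ra$ is a positive integer. The weight which enters at this point is $m\alpha$. Given a step, we put
\begin{gather*}
\Sigma=\Sigma(c),\qquad X=\cO(0),\qquad Y=\cO(m\alpha),\\
E=\End_\Sigma(X),\qquad E^+=\End_{\Sigma\cup\{Y\}}(X),\qquad M=\Hom_\Sigma(X,Y).
\end{gather*}
Thus $E=E(c)$ and $E^+=E(sc)$ for $s$ slightly greater than $1$. We use the notation $\zeta,f,\Omega,\Omega^+,\overline\Omega$ of Section \ref{blowup} for $Z=Z(c)$ and $Z^+=Z(sc)$. Signs and heights of roots refer to $R^+(c)$.

The \emph{conjugate step} is $(s_\alpha c,-\alpha)$. It has the same $m$, $\zeta$ and $\HH(\overline\Omega)$. Since $s_\alpha c=c-m\alpha$, shifting weights by $m\alpha$ identifies its complexes $E$ and $M$ with $\widetilde E=\End_\Sigma(Y)$ and $\widetilde M=\Hom_\Sigma(Y,X)$.

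\begin{prop} For each step there is a monomial $\theta=yq^{mk_\alpha(A)}t^e$ and an exact triangle
\begin{equation}\label{period}
\theta\,E/\alpha\to M\to\zeta M,
\end{equation}
whose first arrow is a map of right $E$--modules. If some crossing from $A$ has root $\alpha$, then $e=0$. If $\widetilde\theta$ belongs to the conjugate step, then $\theta\widetilde\theta=y^2\zeta/t$.
\end{prop}

\begin{proof} Choose a coweight $\nu$ with $\la\alpha,\nu\ra=1$. Choose a gallery from $A$ to $A^\nu$ in which one crossing $A_1\to A_1'$ has root $\alpha$ and no other has root $\pm\alpha$. Apply the functors adapted to $c$. They are also adapted to the regular points just before $c$ on its ray, so they pass to the quotients by $\Sigma$. Normalize each of them by a shift so that it fixes $X$.

A crossing with root $\beta\ne\pm\alpha$ acts on both $X$ and $Y$ by \eqref{eigen}. Since $m\alpha-c=-s_\alpha c$, after normalization it shifts $Y$ by $t^{[s_\alpha\beta<0]-[\beta<0]}$, where a bracket is $1$ if the condition holds and $0$ otherwise. At the crossing $A_1\to A'_1$ we have $j=1-m$ for $X$ and $j=m+1$ for $Y$. The weights $i\alpha$ with $0<i<m$ lie in $\Sigma$. So Proposition \ref{flop} shows that $X$ is fixed, and gives a triangle
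$$yq^{mk_\alpha(A)}X/\alpha\to\Phi_{m-1}Y\to tY.$$
For two alcoves put
$$e(A',A'')=\sum_{\beta>0,\ s_\alpha\beta<0}\bigl(k_\beta(A'')-k_\beta(A')\bigr).$$
Then $e(A,A^\nu)=\la\rho-s_\alpha\rho,\nu\ra=\het\alpha$. The composite equivalence $\Psi$ therefore fixes $X$, and with $e=e(A,A_1)$ it gives a triangle
$$\theta X/\alpha\to\Psi Y\to t^{\het\alpha}Y$$
over the alcove $A^\nu$. Applying $\Hom_\Sigma(X,-)$ and Lemma \ref{alcoves}, we obtain \eqref{period}.

Since $M$ is bounded below, \eqref{period} shows that the part of $H^*M$ of lowest $q$--degree is $\theta S/\alpha$. Hence $\theta$ does not depend on the gallery. If we can take $A_1=A$, then $e=0$. For the conjugate step we may cross the wall from the alcove $A_2$ with $A_2^\nu=A_1'$. The roles of $X$ and $Y$ are exchanged, so the exponent of $t$ in $\widetilde\theta$ is $-e(A,A_2)$. The two exponents add up to $e(A_2,A_1)=e(A_2,A_1')-1=\het\alpha-1$. As $k_\alpha(A)+k_{-\alpha}(A)=1$, this proves the last assertion.
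\end{proof}

We let $a\in M$ be a cocycle representing the image of $1$ under the first arrow of \eqref{period}, and $b\in\widetilde M$ the corresponding cocycle for the conjugate step. Their classes are killed by $\alpha$ and generate the parts of lowest $q$--degree over $S$.

\section{Proof of Theorem \ref{main}: the first reduction}\label{red}

\subsection{}\label{key} The following proposition will be proved in Section \ref{last}. In this section we deduce Theorem \ref{main} from it.

\begin{prop} Let $A$ be standard.

{\rm(i)} Theorem \ref{iwahori} holds.

{\rm(ii)} For each step, the right $\Omega$--module $H^*M$ is generated by the class of $a$, whose annihilator is $(\alpha,df)$.

{\rm(iii)} For each step there is $\kappa\in E$ with $\delta\kappa=ba$, and the cocycle $w=\kappa+b\,\varepsilon_Ya$ of $E^+$ satisfies $\res w\in\bc^\times df/\alpha+\Omega$.
\end{prop}

\subsection{}\label{push} Fix $\lambda\in P^+$. Let $A$ be the standard alcove of the negative Borel subalgebra, and apply Section \ref{springer} to $\lie p=\lie g[x]$. The projection of $V(\lambda)$ to its highest weight space gives a map $\pi^*\cV(\lambda)\to\cO(\lambda)$. Write $\nu^+$ for the dominant conjugate of $\nu$ and put $\Sigma_\lambda=\{\nu\in P:\nu^+<\lambda\}$. Let $W_\lambda$ be the stabilizer of $\lambda$ and $\mathcal H\subset S$ its space of harmonic polynomials. Recall that
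\begin{equation}\label{harm}
\HH(\mathcal H)=\prod_{\alpha\in R^+,\ \la\lambda,\alpha^\vee\ra=0}\frac{1-t\zeta_\alpha}{1-\zeta_\alpha}.
\end{equation}

\begin{lem} For $\mu\in P^+$, the natural map
$$\mathcal H\otimes\Ext_{<\lambda}(\cV(\mu),\cV(\lambda))\to\Ext_{\Sigma_\lambda}(\pi^*\cV(\mu),\cO(\lambda))$$
is an isomorphism.
\end{lem}

\begin{proof} Resolve the structure sheaf of $\widetilde{\lie g}\subset\lie g\times G/B$ by the Koszul complex and apply the Borel--Weil--Bott theorem. We find that $\pi_*\cO(\nu)$ is built from objects $\cV(\nu')$ with
$$\nu'=\sigma\nu+\sigma(\rho-\gamma)-\rho,$$
where $\sigma\in W$ and $\gamma$ is a sum of distinct positive roots. Since $\rho-\gamma$ is a weight of $V(\rho)$, we have $\nu'\le\nu^+$. So $\pi^*$ and $\pi_*$ descend to an adjoint pair between the two quotient categories.

It remains to show that $\pi_*\cO(\lambda)\cong\mathcal H\otimes\cV(\lambda)$ in the quotient. Let $Q\supset B$ be the parabolic subgroup with Weyl group $W_\lambda$. The direct image of $\cO(\lambda)$ on $G\times^Q\operatorname{Lie}Q$ is $S\otimes_{S^{W_\lambda}}\cO(\lambda)=\mathcal H\otimes\cO(\lambda)$. Now use the Koszul complex on $\lie g\times G/Q$. Its initial term gives $\cV(\lambda)$. The other terms give weights $\nu'$ as above, with $\nu=\lambda$ and $(\gamma,\lambda)>0$. The equality $\nu'=\lambda$ would force $\sigma\in W_\lambda$ and $\gamma=\rho-\sigma^{-1}\rho$, and hence $(\gamma,\lambda)=0$. So these terms vanish in the quotient.
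\end{proof}

\subsection{}\label{path} Choose a strictly antidominant $c_0$ and a number $\epsilon$ with $|c_0|\ll\epsilon\ll1$. Let $c=c_0+s\lambda$, where $s$ decreases from $\epsilon$ to $-\epsilon$, and put
$$\Sigma_c=\lambda+\Sigma(c-\lambda),\qquad N(c)=\Hom_{\Sigma_c}(\pi^*\cV(\lambda),\cO(\lambda)).$$
At the initial point $c'$, the set $\Sigma_c$ consists of the weights shorter than $\lambda$. A weight $\nu\neq\lambda$ with $|\nu|=|\lambda|$ lies in $\Sigma_c$ when $(\lambda-\nu,c)<0$. So the sets increase, and at the final point $c''$ they contain all such $\nu$. We choose $c_0$ so that $c-\lambda$ is generic at both ends and whenever a weight enters. Note that $R^+(c-\lambda)=-R^+$.

The set $\Sigma_\lambda$ is saturated for $c'$ and has $\lambda$ as a boundary point. If $\mu\not\ge\lambda$, the same is true of its union with the set of weights of $V(\mu)$, and $\pi^*\cV(\mu)$ vanishes in the quotient by this union. Lemma \ref{orth}(ii) and Lemma \ref{push} now prove Theorem \ref{main}(i). They also give
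\begin{equation}\label{bottom}
H^*N(c')=\mathcal H\otimes\mathbb E_\lambda.
\end{equation}
At the other end, $\pi^*\cV(\lambda)\to\cO(\lambda)$ becomes an isomorphism, so Theorem \ref{iwahori} gives
\begin{equation}\label{top}
H^*N(c'')=\Omega(c''-\lambda).
\end{equation}
This is the algebra of relative forms on $Z(\mathbf m)$ with $m_\alpha=\la\lambda,\alpha^\vee\ra+1$.

\subsection{}\label{descent} By Lemma \ref{orth}, $H^*N(c)$ changes only when a weight $s_\alpha\lambda=\lambda+m\alpha$ enters, where $\alpha\in-R^+$ and $m>0$. Then $(c-\lambda,\alpha)$ is a step with $\zeta=\zeta_{-\alpha}$. We use the notation of Section \ref{steps} with all weights shifted by $\lambda$, and write $N\to N^+$ for the resulting map.

\begin{lem} If $H^*N^+$ is torsion--free over $S$, then $H^*N\to H^*N^+$ is injective and
$$\HH(H^*N^+)=\frac{1-t\zeta}{1-\zeta}\,\HH(H^*N).$$
\end{lem}

\begin{proof} Move the Borel subalgebra, through Borel subalgebras containing $\lie g_\alpha$, to one for which $\alpha$ is simple. The functors adapted to $c$ are of the form $\Phi_0$ or $\Phi_{-1}$. So they preserve $X$, $Y$ and $\pi^*\cV(\lambda)$ up to shifts, and we may assume that $A$ has a crossing with root $\alpha$ and $k=0$. Then $\deg a=y$ and $\deg b=y\zeta/t$.

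Let $\pi_\alpha$ denote the map of Section \ref{springer} for the parahoric $\lie p$ of this crossing. We have $\pi^*\cV(\lambda)=\pi_\alpha^*F$ for a compact object $F$ of $\cD_{\lie p}$. Since $\la c,\alpha^\vee\ra=0$, the set $\Sigma$ is stable under $s_\alpha$. Divide $\cD_{\lie p}$ by the objects given by $L$--modules with weights in $\Sigma$. Let $U$ be the object given by the simple $L$--module with extreme weights $\lambda$ and $s_\alpha\lambda$, and put $K=\End_\Sigma(U)$.

The variety $\widetilde{\lie l}$ is a divisor in $\lie l\times\mathbf P^1$, and $\cO(\nu)$ is resolved there by $t\cO(\nu+\alpha)\to\cO(\nu)$. Taking cohomology on $\mathbf P^1$ shows that $\pi_\alpha^*$ and $\pi_{\alpha*}$ descend to the quotients, and that there
$$\pi_{\alpha*}X\cong U,\qquad \pi_{\alpha*}Y\cong tU.$$
Hence $K=\Hom_\Sigma(\pi_\alpha^*U,X)$ and $N=\Hom_\Sigma(F,U)$.

The weight filtration gives a triangle $Y\to\pi_\alpha^*U\to X$. It does not split, because $\Hom_\Sigma(\pi_\alpha^*U,Y)=tK$ vanishes in $t$--degree zero. So its connecting map is a nonzero multiple of $a$. Since $\pi_\alpha^*U\cong X$ modulo $Y$, we have a homomorphism $H^*K\to H^*E^+=\Omega^+$. Its image contains $\Omega$. It also contains the class of $w$, which is the image of the morphism $\pi_\alpha^*U\to X$ extending $b$ by means of $\kappa$. By Proposition \ref{key}(iii), the image contains $\Omega[df/\alpha]$. On the other hand, the triangle $E\to K\to\widetilde M$ and Proposition \ref{key}(ii) give
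$$\HH(H^*K)\le\HH(\Omega)+(y\zeta/t)\,\HH(\overline\Omega)=\HH(\Omega[df/\alpha]).$$
Therefore $H^*K=\Omega[df/\alpha]$, and $H^*E^+=(H^*K)[u]/(\alpha u-f)$ with $\deg u=\zeta$.

Let $X^+$ be the projection of $X$ to the right orthogonal of $Y$. It is built from $X$ and $Y$, so $\pi_{\alpha*}X^+$ lies in the localizing subcategory generated by $U$. It follows that
$$N^+=\Hom_\Sigma(F,\pi_{\alpha*}X^+)=\Hom_\Sigma(U,\pi_{\alpha*}X^+)\otimes^L_KN=E^+\otimes^L_KN.$$
As $H^*E^+$ has a free resolution of length one over $H^*K$, the cokernel of $\alpha u-f$ on $(H^*N)[u]$ embeds in $H^*N^+$, and the quotient is a shift of the kernel of $\alpha u-f$.

Suppose that $H^*N\to H^*N^+$ has a kernel, and take a nonzero element of the kernel of least $q$--degree. It equals $(\alpha u-f)g(u)$ for a nonzero polynomial $g$. The leading coefficient of $g$ has smaller $q$--degree and is killed by $\alpha$. Since $H^*N^+$ is torsion--free, this coefficient lies in the kernel too, which is a contradiction. Thus $H^*N$ is torsion--free, $\alpha u-f$ is injective on $(H^*N)[u]$, and the formula follows.
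\end{proof}

\subsection{} \emph{Proof of Theorem \ref{main}(ii).} Apply Lemma \ref{descent} repeatedly, starting from \eqref{top}. All the maps are compatible with restriction to $\lie h$, so by \eqref{bottom} the space $\mathcal H\otimes\mathbb E_\lambda$ embeds in $\Omega_\infty$. With \eqref{harm} and \eqref{gens} we also obtain
$$\HH(\mathbb E_\lambda)=\HH(\Omega(c''-\lambda))\prod_{\alpha\in R^+}\frac{1-\zeta_\alpha}{1-t\zeta_\alpha}=\HH(\Omega(\Op^\lambda)).$$
It therefore suffices to show that the subalgebra $\mathbb E_\lambda$ of $\Omega_\infty$ contains $\bc[\Op^\lambda]$ and is stable under $D$.

The elements of $\mathbb E_\lambda$ are $W_\lambda$--invariant, being restrictions of $G$--invariant cochains. Hence $\mathbb E_\lambda$ is the space of $W_\lambda$--invariants in $\mathcal H\cdot\mathbb E_\lambda=H^*N(c')$. By Theorem \ref{iwahori}, $H^*N(c')$ contains $\bc[Z(c'-\lambda)]$. This space has $m_\alpha=\max(\la\lambda,\alpha^\vee\ra,1)$, so its ring of functions contains $\bc[\Op^\lambda]$. If $\alpha$ is simple and $\la\lambda,\alpha^\vee\ra=0$, then $p_-+h(x)$ and $p_-+s_\alpha h(x)$ are conjugate under $\exp(\bc[[x]]e_\alpha)$. So $\bc[\Op^\lambda]$ consists of invariants and lies in $\mathbb E_\lambda$.

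Finally, $\varphi\mapsto\psi'$, $\psi\mapsto0$ defines a $G$--equivariant odd derivation of $C_{\lie g}$ which anticommutes with $\delta$. It extends to Drinfeld's model by killing the adjoined morphisms, and it restricts to $D$ on $\Omega_\infty$. Hence $\mathbb E_\lambda$ is stable under $D$. \qed

\section{Proof of Proposition \ref{key}}\label{last}

Throughout this section $A$ is standard, and $\lie i=\lie i_A=\lie b+x\lie g[x]$. We first study the two ends of a generic ray, and then compare them by induction on the $q$--degree.

\subsection{}\label{limit} We begin with the far end.

\begin{lem} If $c$ is generic, then $\res:\varinjlim_{s}H^*E(sc)\to\Omega_\infty$ is an isomorphism.
\end{lem}

\begin{proof} By Drinfeld's model, the limit is $\Ext_\Pi(\cO(0),\cO(0))$, where $\Pi=\{\mu\in P:(\mu,c)>0\}$. Let $\lie u=\lie i_A^+\oplus\xi\lie i$, and let $\lie u'$ be the sum of its weight spaces $\lie u_\beta$ with $(\beta,c)\ge0$. The coinduced module $J=(U(\lie u)/U(\lie u)\lie u')^*$ has an exhaustive filtration with one--dimensional quotients. The first is trivial and the others have weights in $\Pi$. So the map $\cO(0)\to C^*(\lie u;J)$ becomes an isomorphism in the quotient by $\Pi$.

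By Shapiro's lemma, $C^*(\lie u;J)$ is quasi--isomorphic to $C^*(\lie u')$. This complex has no weights in $\Pi$, so it is right orthogonal to $\Pi$. Its part of weight zero is $\Omega_\infty$, and the lemma follows.
\end{proof}

\subsection{}\label{start} Near the origin $\Sigma(c)$ is empty, and $E(c)$ is the relative cochain complex $E_0=C^*(\lie i,\lie h;\Sym\lie i^*)$. Let $Z_0$ be the space of Lemma \ref{opers}(iii) and $\Omega_0$ its algebra of relative forms. A point of $Z_0$ is an element $h_0\in\lie h$ together with an arc in $\lie h/W$ starting at the image of $h_0$.

\begin{lem} We have $\res(H^*E_0)\subset\Omega_0$.
\end{lem}

\begin{proof} An element $F$ of $H^0E_0$ is an invariant polynomial on $\lie i$. Apply Section \ref{opers} to $\lie g$ itself, with $p_-\in\lie b$ and all $m_\alpha=1$. The affine space used there lies in the completion of $\lie i$, so $F$ defines a function on $Z_0$. By invariance under the torus, $F(p_-+h(x))=F(h(x))$. Thus $\res(H^0E_0)\subset\bc[Z_0]$.

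Regard the $P_j$ as invariant polynomials on $\lie g$. For $k\ge0$, the map $\sigma(\varphi)=x^k\nabla P_j(\varphi)$ is an equivariant map on $\lie i$ with $[\sigma(\varphi),\varphi]=0$. So the odd derivation $\psi\mapsto\sigma(\varphi)$, $\varphi\mapsto0$ acts on $E_0$ and anticommutes with $\delta$. On $\Omega_\infty$ it restricts to contraction with the vector field
$$v_{j,k}:\ h(x)\mapsto x\partial_x\bigl(x^k\nabla P_j(h(x))\bigr).$$
Hence, if $\eta\in\res(H^*E_0)$, every complete contraction of $\eta$ with these vector fields is a regular function on $Z_0$.

The $v_{j,k}$ are regular on $Z_0$. Indeed, the $W$--invariant functions $(\nabla P_i,\nabla P_j)$ and one--forms $(\nabla P_i,\mathrm d\nabla P_j)$ on $\lie h$ come from $\lie h/W$, the latter by \cite{So}. The Miura map is an isomorphism where $h_0$ is regular, so $\eta$ is a form on $Z_0$ with poles at most along the divisors $\alpha(h_0)=0$. It involves only finitely many coordinates. It is therefore enough to show that the $v_{j,k}$ span the relative tangent space, modulo any power of $x$, at a general point of such a divisor.

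At such a point, local coordinates on $\lie h/W$ are given by $\alpha^2$ and the linear functions on $\lie h'=\ker\alpha$. The arc lifts to $h(x)=h'(x)+x^{1/2}g(x)\alpha^\vee$, where $h'(x)\in\lie h'[[x]]$ and $g$ is a unit of $\bc[[x]]$. The $\nabla P_j(h(x))$ form a $\bc[[x]]$--basis of $\lie h'[[x]]\oplus x^{1/2}\bc[[x]]\alpha^\vee$. The operator $x\partial_x$ maps this space onto $x\lie h'[[x]]\oplus x^{1/2}\bc[[x]]\alpha^\vee$. The differential of $\lie h\to\lie h/W$ maps the latter onto the space of all variations of the arc which vanish at $x=0$, as required.
\end{proof}

\subsection{}\label{cyclic} Fix $n\ge0$. Our inductive hypothesis is the following.

(a) For every generic $c$, Theorem \ref{iwahori} holds in $q$--degrees less than $n$.

(b) For every step with $m<n$, Proposition \ref{key}(iii) holds and $a\cdot df=0$ in $H^*M$.

\noindent We shall prove these statements with $n+1$ in place of $n$. The proposition then follows, part (ii) being given by the next lemma. By the \emph{relative degree} of an element of $M$ we mean its $q$--degree minus that of $a$.

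\begin{lem} For every step, $H^*M=a\,\overline\Omega\cong\theta\,\overline\Omega$ in relative degrees less than $n$.
\end{lem}

\begin{proof} In these degrees $H^*(E/\alpha)=\Omega/\alpha$ by (a), and \eqref{period} gives an exact sequence
$$y\zeta\,H^*M\xrightarrow{\ \partial\ }\theta\,\Omega/\alpha\to H^*M\to\zeta\,H^*M\xrightarrow{\ \partial\ }y^{-1}\theta\,\Omega/\alpha.$$
We use induction on the relative degree. Since $\zeta$ has $q$--degree $m>0$, in the degree under consideration the source of the first arrow is $y\zeta\theta\,\overline\Omega$. By (b), its image contains $\theta\,df\cdot\Omega/\alpha$, which has the same Hilbert series. (In relative degrees less than $m$ both spaces are zero.) So $\partial$ is injective with exactly this image, and the lemma follows.
\end{proof}

\subsection{}\label{bound} For a step, let $Q$ be the cone of $E\to E^+$. By \eqref{cone},
$$Q=y^{-1}\,\widetilde M\otimes^L_{\widetilde E}M.$$
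Since $\theta\widetilde\theta=y^2\zeta/t$, the complex $Q$ lies in $q$--degrees at least $m$. Its part of $q$--degree $n$ depends only on $\widetilde E$, $\widetilde M$ and $M$ in (relative) degrees at most $n-m$, and there we know their cohomology.

By Lemma \ref{cyclic} for the conjugate step, in this range $H^*\widetilde M$ is the quotient of the free supercommutative algebra $H^*\widetilde E$ by one even generator of degree $t$ and one odd generator of degree $y\zeta$. It therefore has a free resolution whose generators are counted by $\widetilde\theta(1+t/y)/(1-\zeta)$. The K\"unneth spectral sequence and \eqref{jump} now give, in $q$--degree $n$,
\begin{equation}\label{estimate}
\HH(H^*Q)\le\frac{y\zeta}{t}\cdot\frac{1+t/y}{1-\zeta}\,\HH(\overline\Omega)=\HH(\Omega^+)-\HH(\Omega).
\end{equation}
In this degree $H^*Q$ also vanishes after inverting $\alpha$. If $m=n$, only $\Tor^S(S/\alpha,S/\alpha)$ contributes, and in $q$--degree $n$ we get
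\begin{equation}\label{lowest}
H^*Q=(y\zeta/t)\,S/\alpha\ \oplus\ \zeta\,S/\alpha.
\end{equation}
The first summand is generated by the class of $b\otimes a$.

\subsection{}\label{sandwich} Fix a generic ray and work in $q$--degree $n$. Only the finitely many steps with $m\le n$ have any effect in this degree. They give maps $E_0\to E_1\to\dots\to E_l$ with cones $Q_1,\dots,Q_l$, and inclusions $\Omega_0\subset\Omega_1\subset\dots\subset\Omega_l$. By Lemma \ref{limit} and \eqref{gens}, we have $H^*E_l=\Omega_l=\Omega_\infty$ in this degree.

Let $\Gamma_i$ be the cokernel of $H^*E_{i-1}\to H^*E_i$. It embeds in $H^*Q_i$. By Lemma \ref{start} and \eqref{estimate},
\begin{align*}
\HH(\Omega_\infty)-\HH(\Omega_0)&\le\HH\bigl(\Omega_\infty/\res H^*E_0\bigr)\le\sum_i\HH(\Gamma_i)\\
&\le\sum_i\HH(H^*Q_i)\le\HH(\Omega_\infty)-\HH(\Omega_0).
\end{align*}
All the coefficients are finite, so equality holds throughout. In particular $\Gamma_i=H^*Q_i$, so all the maps $H^*E_{i-1}\to H^*E_i$ are injective. We conclude that, in $q$--degree $n$, $\res$ embeds each $H^*E_i$ in $\Omega_\infty$, that $\HH(H^*E_i)=\HH(\Omega_i)$, and that $H^*E_0=\Omega_0$.

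\subsection{}\label{identify} We next prove that $H^*E_i=\Omega_i$ in $q$--degree $n$, by induction on $i$. Consider a step for which $H^*E=\Omega$ in this degree. Since the Hilbert series agree, it suffices to show that the algebra $H^*E^+$ contains $f/\alpha$ and $df/\alpha$. For $m<n$ this is (a).

Suppose that $m=n$. The class of $ba$ is killed by $\alpha$, and $H^*E$ is torsion--free in $q$--degree $n$. So $ba=\delta\kappa$ for some $\kappa$. The cocycle $w=\kappa+b\,\varepsilon_Ya$ maps to the class of $\pm b\otimes a$ in $H^*Q$. By \eqref{lowest}, in $q$--degree $n$ we have
$$H^*E^+=\Omega+Sw+Su,\qquad \deg w=y\zeta/t,\quad\deg u=\zeta,\qquad \alpha w,\ \alpha u\in\Omega.$$

Every later step on the ray with $m\le n$ has a root $\beta\ne\pm\alpha$, and its cokernel is killed on inverting $\beta$. Since $df/\alpha\in\Omega_\infty$, there is a product $g$ of such roots for which $g\,df/\alpha\in H^*E^+$. Thus
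$$g\,df\equiv g'\cdot(\alpha w)\pmod{\alpha\Omega}$$
for some $g'\in S$. The one--forms in $\Omega/\alpha$ are a free module over the domain $\bc[Z]/\alpha$, with a basis containing $df$, and $g\neq0$ in this domain. So $\alpha w$ is a nonzero multiple of $df$ modulo $\alpha\Omega$. The two have the same degree, so the multiple is a scalar. This proves Proposition \ref{key}(iii) for the step.

In the same way $g\,f\equiv g'\cdot(\alpha u)$ modulo $\alpha$, for some such $g$ and some $g'\in S$. Since $f$ is a polynomial generator over $S$, it follows that $\alpha u$ is a nonzero scalar multiple of $f$ modulo $\alpha$. Hence $H^*E^+$ contains $f/\alpha$ and $df/\alpha$. This proves (a) for $n+1$.

\subsection{} It remains to prove that $a\cdot df=0$ for a step with $m=n$. By Section \ref{identify} for the conjugate step, $ab=\delta\widetilde\kappa$ for some $\widetilde\kappa\in\widetilde E$. Choose $\tau\in M$ with $\delta\tau=\alpha a$, and put $\eta=\alpha\kappa+b\tau\in E$. The elements $a$, $b$, $\kappa$ and $\widetilde\kappa$ have cohomological degree one, and $\tau$ has cohomological degree zero. Then $\eta$ is a cocycle and
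$$\alpha w-\eta=\delta(b\,\varepsilon_Y\tau),\qquad a\eta=\alpha(a\kappa+\widetilde\kappa a)+\delta(\widetilde\kappa\tau).$$
By the first identity, the class of $\eta$ is a nonzero scalar multiple of $df$ modulo $\alpha\Omega$.

The element $a\kappa+\widetilde\kappa a$ is a cocycle of $M$, of cohomological degree two and relative degree $m$. In this $q$--degree, $\zeta H^*M$ is concentrated in cohomological degree one. By \eqref{period}, the class of this cocycle therefore comes from $\theta\,\Omega/\alpha$, and so is killed by $\alpha$. The second identity now shows that $a\eta=0$ in $H^*M$, and hence that $a\cdot df=0$.

This proves (b) for $n+1$ and completes the proof of Proposition \ref{key}, and with it the proofs of Theorems \ref{main} and \ref{iwahori}. \qed

\begin{thebibliography}{BBCKL}

\bibitem[BBCKL]{BBCKL} M. Bennett, A. Berenstein, V. Chari, A. Khoroshkin and S. Loktev, \emph{Macdonald polynomials and BGG reciprocity for current algebras}, Selecta Math. \textbf{20} (2014).

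\bibitem[BCM]{BCM} M. Bennett, V. Chari and N. Manning, \emph{BGG reciprocity for current algebras}, Adv. Math. \textbf{231} (2012).

\bibitem[Be]{Be} R. Bezrukavnikov, \emph{Quasi-exceptional sets and equivariant coherent sheaves on the nilpotent cone}, Represent. Theory \textbf{7} (2003).

\bibitem[BR]{BR} R. Bezrukavnikov and S. Riche, \emph{Affine braid group actions on derived categories of Springer resolutions}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{45} (2012).

\bibitem[CI]{CI} V. Chari and B. Ion, \emph{BGG reciprocity for current algebras}, Compos. Math. \textbf{151} (2015).

\bibitem[Ch1]{Ch1} I. Cherednik, \emph{Double affine Hecke algebras and Macdonald's conjectures}, Ann. of Math. \textbf{141} (1995).

\bibitem[Ch2]{Ch2} I. Cherednik, \emph{Intertwining operators of double affine Hecke algebras}, Selecta Math. \textbf{3} (1997).

\bibitem[Dr]{Dr} V. Drinfeld, \emph{DG quotients of DG categories}, J. Algebra \textbf{272} (2004).

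\bibitem[FKKM]{FKKM} E. Feigin, S. Kato, A. Khoroshkin and I. Makedonskyi, \emph{Categorification of DAHA and Macdonald polynomials}, arXiv:2103.10009.

\bibitem[FGT]{FGT} S. Fishel, I. Grojnowski and C. Teleman, \emph{The strong Macdonald conjecture and Hodge theory on the loop Grassmannian}, Ann. of Math. \textbf{168} (2008).

\bibitem[FG]{FG} E. Frenkel and D. Gaitsgory, \emph{Weyl modules and opers without monodromy}, in: Arithmetic and Geometry around Quantization, Progr. Math. \textbf{279}, Birkh\"auser, 2010.

\bibitem[FT]{FT} E. Frenkel and C. Teleman, \emph{Self-extensions of Verma modules and differential forms on opers}, Compos. Math. \textbf{142} (2006).

\bibitem[HLS]{HLS} D. Halpern-Leistner and S. Sam, \emph{Combinatorial constructions of derived equivalences}, J. Amer. Math. Soc. \textbf{33} (2020).

\bibitem[Ha]{Ha} P. Hanlon, \emph{Cyclic homology and the Macdonald conjectures}, Invent. Math. \textbf{86} (1986).

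\bibitem[Ke]{Ke} B. Keller, \emph{Deriving DG categories}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{27} (1994).

\bibitem[Kh]{Kh} A. Khoroshkin, \emph{Highest weight categories and Macdonald polynomials}, arXiv:1312.7053.

\bibitem[Ko]{Ko} B. Kostant, \emph{On Whittaker vectors and representation theory}, Invent. Math. \textbf{48} (1978).

\bibitem[Ma]{Ma} I. G. Macdonald, \emph{Affine Hecke algebras and orthogonal polynomials}, Cambridge University Press, 2003.

\bibitem[Ne]{Ne} A. Neeman, \emph{The connection between the $K$-theory localization theorem of Thomason, Trobaugh and Yao and the smashing subcategories of Bousfield and Ravenel}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{25} (1992).

\bibitem[Sl]{Sl} W. Slofstra, \emph{Twisted strong Macdonald theorems and adjoint orbits}, J. Algebra \textbf{449} (2016).

\bibitem[So]{So} L. Solomon, \emph{Invariants of finite reflection groups}, Nagoya Math. J. \textbf{22} (1963).

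\bibitem[VdB]{VdB} M. Van den Bergh, \emph{Three-dimensional flops and noncommutative rings}, Duke Math. J. \textbf{122} (2004).

\end{thebibliography}

\end{document}
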